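\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Kh}{\mathscr H}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\be}{\mathbf e}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\mult}{mult}

\title{Full Twists and Torsion in Khovanov Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kelomäki showed that when a 2-torus braid and a 3-torus braid are glued to a fixed tangle, finitely many of the resulting links determine the Khovanov homology of all of them. We treat any number of torus braids on any number of strands. If the twists have the same sign, the integral Khovanov homologies form a finitely generated module over a polynomial ring, so their torsion is bounded and they obey linear recursions. This applies to the torus links $T(n,m)$ for every fixed $n$. We also determine exactly for which numbers of strands only finitely many groups occur. With twists of opposite signs the torsion can be unbounded: closed 4-braids have torsion of order $2^s$ for every $s$, and every finite abelian group embeds in the Khovanov homology of a knot of braid index at most 6.
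\end{abstract}

\tableofcontents

\section{Introduction}

The Khovanov homology $\Kh^{*,*}$ \cite{Kho00} of a single link can be found with Bar-Natan's scanning algorithm \cite{BN07}. For an infinite family of links one also needs a reason for the computation to repeat itself. Kelomäki \cite{Kel23} gave such a reason for torus braids on two and three strands, by simplifying their complexes with discrete Morse theory. His main theorem concerns the links $L(k,m)$ obtained by gluing $(\sigma_1\sigma_2)^k$ and $\sigma_1^m$ to a fixed tangle. It says that, up to isomorphism, only finitely many groups $\Kh^{h,j}(L(k,m))$ occur as $h,j,k,m$ range over $\Z$. In \cite{Kel25} he proved two recursions for the 4-strand torus links. These leave part of the homology undetermined, and a third recursion that would complete them was left open.

In this paper we allow any number of torus braids on any number of strands. As in \cite{Kel23}, $\sigma_i$ is a negative crossing when the strands point upwards. Write $F_n=(\sigma_1\cdots\sigma_{n-1})^n$ for the full twist. Fix an oriented link diagram with $r$ disjoint boxes, the $i$th of which contains $n_i\ge2$ parallel strands. For $k\in\Z^r$, let $L(k)$ be the link obtained by putting $F_{n_i}^{k_i}$ into the $i$th box. We call $L$ a \emph{twist family of type} $(n_1,\dots,n_r)$. Nothing is lost by using full twists: a family built from powers of $\sigma_1\cdots\sigma_{n-1}$ is a finite union of twist families, and orientations only shift the gradings. Throughout, $\N=\{0,1,2,\dots\}$.

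\begin{theorem}\label{thm:fg}
For any twist family, $\bigoplus_{k\in\N^r}\Kh^{*,*}(L(k))$ is a finitely generated graded module over the polynomial ring
\[
S=\Z[\alpha_{i,p}\mid 1\le i\le r,\ 0\le p\le n_i/2].
\]
The variable $\alpha_{i,p}$ raises $k_i$ by one and has bidegree
\[
(h_{i,p},j_{i,p})=s_i-\big(2p(n_i-p),\,2p(n_i-p+1)\big).
\]
Here $s_i$ depends only on the oriented strands in the $i$th box, and equals $(0,-n_i(n_i-1))$ if they all point upwards. Consequently:
\begin{enumerate}
\item One positive integer annihilates the torsion of $\Kh^{*,*}(L(k))$ for all $k\in\N^r$.
\item Let $\Gamma$ be $\Z$ or a cyclic group of prime power order, and let $\mult_\Gamma$ count summands isomorphic to $\Gamma$. There is a Laurent polynomial $N_\Gamma$ with
\[
\sum_{k\in\N^r}\sum_{h,j}\mult_\Gamma\big(\Kh^{h,j}(L(k))\big)\,\tau^kt^hq^j=\frac{N_\Gamma(\tau,t,q)}{\prod_{i,p}\big(1-\tau_i\,t^{h_{i,p}}q^{j_{i,p}}\big)}.
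\]
\end{enumerate}
\end{theorem}

Thus finitely many of the links $L(k)$, $k\in\N^r$, determine the integral homology of all of them by linear recursions. Mirror images give the same conclusion for $k\in-\N^r$. In particular, for each $n$ only finitely many orders of torsion occur among all the torus links $T(n,m)$. The next theorem gives the exact range in which Kelomäki's stronger form of finiteness holds.

\begin{theorem}\label{thm:types}
For $r\ge1$ and $2\le n_1\le\dots\le n_r$ the following are equivalent.
\begin{enumerate}
\item For every twist family of type $(n_1,\dots,n_r)$, the groups $\Kh^{h,j}(L(k))$ with $h,j\in\Z$ and $k\in\Z^r$ fall into finitely many isomorphism classes.
\item The same holds with $k$ restricted to $\N^r$.
\item The type is $(2)$, $(3)$, $(4)$, $(5)$ or $(2,3)$.
\end{enumerate}
\end{theorem}

The types $(2)$, $(3)$ and $(2,3)$ are the theorem of \cite{Kel23}, and we prove them again. The proof also gives complete sets of recursions for 4- and 5-strand torus links, see Example \ref{ex:torus}.

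Przytycki and Sazdanović \cite{PS14} conjectured bounds on the torsion of a closed braid in terms of its number of strands. Closed 3-braids indeed have only $\Z/2\Z$ torsion, as Schütz \cite{Sch25} proved after partial results in \cite{CLSS22,Kel23}. For four strands the proposed bounds were disproved by Mukherjee, Przytycki, Silvero, Wang and Yang \cite{MPSWY18}. They found $\Z/2^s\Z$ in the homology of the flat 2-cable of $T(2,2s+1)$ for $s\le23$, and conjectured that this continues. Mukherjee and Schütz \cite{MS21} realized $\Z/p^s\Z$ for $p\in\{3,5,7\}$ and all $s$, and conjectured that their construction works for all odd primes. Their links are connected sums, whose braid index grows with $s$. To our knowledge it was not known that every prime occurs, nor that torsion is unbounded at any fixed braid index.

\begin{theorem}\label{thm:torsion}
\begin{enumerate}
\item There is a constant $C$ such that for all $s>C$ the Khovanov homology of the closure of $(\sigma_2\sigma_1\sigma_3\sigma_2)^{2s+1}$ has an element of order $2^{s-C}$.
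\item Every finite abelian group is a subgroup of $\Kh^{*,*}(K)$ for some knot $K$ which is the closure of a 6-braid.
\end{enumerate}
\end{theorem}

Together with Schütz's theorem, this shows that the torsion of closed $n$-braids is bounded exactly when $n\le3$. The links in the first part lie in a single twist family, with twists of opposite signs, so the sign condition in Theorem \ref{thm:fg} cannot be dropped. We do not obtain the conjectures of \cite{MPSWY18,MS21} in their exact form, since we lose the constant $C$ and find subgroups rather than direct summands. We also do not know whether every prime occurs for 4- or 5-braids. Unlike those in \cite{Kel23,Kel25}, our constants are not explicit, because they come from the Hilbert basis theorem.

Our method is not to simplify the complex of $F_n$, but to compare it with the identity braid through a few chain maps. The idea of such \emph{eigenmaps} is due to Elias and Hogancamp \cite{EH17}, who used them to diagonalize the full twist for Soergel bimodules in characteristic zero \cite{EH18}. Viewing the powers of the full twist as a graded ring goes back to Gorsky, Negu\c{t} and Rasmussen \cite{GNR21}, and Hogancamp \cite{Hog19} proved finite generation for the limit of infinitely many twists. Torsion requires eigenmaps over $\Z$, which we extract from a computation of Ren \cite{Ren23}. For opposite signs we use a quotient of the module in Theorem \ref{thm:fg} which plays the role of local cohomology. That local cohomology can have unbounded integer torsion is known from the work of Singh \cite{Sin00}.

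\section{Preliminaries}

\subsection{Khovanov complexes of tangles}

We work in Bar-Natan's category of dotted cobordisms over $\Z$ \cite[Section 11.2]{BN05}, in which two dots on one component give zero. A saddle has degree $-1$ and a dot has degree $-2$. Between crossingless diagrams without circles there are no cobordisms of positive degree. Complexes are bounded unless we say otherwise. For $\lambda=(h,j)$, the complex $X\sh\lambda$ is $X$ with homological degree raised by $h$ and internal degree raised by $j$. We write $\Hom^\lambda(X,Y)$ for the group of homotopy classes of degree-preserving chain maps $X\sh\lambda\to Y$.

The complex $XY$ is $X$ stacked on top of $Y$, and $X\sqcup Y$ is the two placed side by side. Stacking of morphisms is written $f\otimes g$, and a complex also stands for its identity morphism. Let $1_n$ be the trivial braid. Let $\cup_i$ be the crossingless tangle with $n$ top and $n-2$ bottom endpoints in which a cup joins the top points $i$ and $i+1$. Let $\cap_i$ be its reflection and $e_i=\cup_i\cap_i$. We identify a braid with its complex, normalized by
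\[
\sigma_i=\big(e_i\sh{-1,-1}\to 1_n\big),\qquad \sigma_i^{-1}=\big(1_n\to e_i\sh{1,1}\big).
\]
This differs from the oriented convention by an overall shift.

We use the following facts from \cite{BN05}. Gluing in a planar arc diagram respects homotopies and mapping cones. The braid relations hold up to homotopy equivalence, so stacking a braid on either side is an autoequivalence. If $X$ is a complex on $n$ strands, then $\Hom^{*,*}(1_n,X)$ is the homology of the closure of $X$, with internal degree lowered by $n$.

Put $F_0=1_0$, $F_1=1_1$ and
\[
\lambda^{(n)}_p=\big(-2p(n-p),\,-2p(n-p+1)\big),\qquad\text{so that}\qquad \lambda_p^{(n)}=\lambda_1^{(n)}+\lambda_{p-1}^{(n-2)}.
\]
Pulling a cup or a cap through the full twist, and counting the signs of the crossings removed, gives
\begin{equation}\label{eq:pull}
F_n\cup_i\simeq \cup_iF_{n-2}\sh{\lambda_1^{(n)}},\qquad \cap_iF_n\simeq F_{n-2}\cap_i\sh{\lambda_1^{(n)}}.
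\end{equation}
The complex of the mirror image $L^!$ is dual to that of $L$ \cite{Kho00}. Hence there is an exact sequence, natural for saddle maps,
\begin{equation}\label{eq:dual}
0\to\Ext(\Kh^{h+1,j}(L),\Z)\to\Kh^{-h,-j}(L^!)\to\Hom(\Kh^{h,j}(L),\Z)\to0 .
\end{equation}

\subsection{Two results on torus links}

For $0\le p\le n/2$ put $h^{(n)}_p=2p(n-p)$ and $q^{(n)}_p=n^2-2n+h^{(n)}_p+2p$. The following is contained in Theorem 2.1 and Corollary 2.2 of \cite{Ren23}. The coefficients are integers, $T(n,n)$ is the positive torus link and $U$ is the unknot.

\begin{theorem}[Ren]\label{thm:ren}
Write $(h,q)=(h_p^{(n)},q_p^{(n)})$.
\begin{enumerate}
\item $\Kh^{h,q}(T(n,n))\cong\Z$. Moreover $\Kh^{h,j}(T(n,n))=0$ for $j<q$, and $\Kh^{h+1,j}(T(n,n))=0$ for $j\le q$.
\item For $p\ge1$, the saddle cobordism $T(n-2,n-2)\sqcup U\to T(n,n)$ maps the homology in bidegree $(h_{p-1}^{(n-2)},q_{p-1}^{(n-2)}-1)$ isomorphically onto $\Kh^{h,q}(T(n,n))$.
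\end{enumerate}
\end{theorem}

The saddle is the one between two neighbouring components of $T(n,n)$. The cyclic symmetry of the link carries any such pair to any other.

The second result is used only for the implication $2\Rightarrow3$ of Theorem \ref{thm:types}. It is Hogancamp's model \cite[Sections 1.2 and 1.4]{Hog19} for the endomorphisms of the categorified Jones--Wenzl projector, which is the limit of the complexes $F_n^k$ \cite{Roz14}.

\begin{theorem}[Hogancamp, Rozansky]\label{thm:hog}
Let
\[
\mathcal V_n=\Z[w_1,\dots,w_n]/(w_1^2)\otimes\Lambda[\theta_2,\dots,\theta_n],\quad \deg w_i=(2-2i,2i),\quad \deg\theta_i=(1-2i,2i+2).
\]
There is a $\Z[w_1,\dots,w_n]$-linear differential $d$ of bidegree $(1,0)$ on $\mathcal V_n$, with $d(1)=0$, such that for each $(h,j)$ and all large $k$ we have $H^{h,j}(\mathcal V_n)\cong\Hom^{h,-j}(1_n,F_n^k)$.
\end{theorem}

\section{Eigenmaps for torus braids}

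\subsection{Adding a full twist to \texorpdfstring{$n$}{n}-torus braids}

\begin{proposition}\label{prop:eigen}
For $0\le p\le n/2$ the group $\Hom^{\lambda_p^{(n)}}(1_n,F_n)$ is infinite cyclic. A generator $\alpha_p=\alpha_p^{(n)}$ has the following properties.
\begin{enumerate}
\item We can take $\alpha_0$ to be the inclusion of the smoothing $1_n$ into $F_n$.
\item For $p\ge1$ and every $i$, the equivalence \eqref{eq:pull} identifies $\alpha_p^{(n)}\otimes\cup_i$ with $\pm\cup_i\otimes\,\alpha_{p-1}^{(n-2)}$.
\item $\alpha_p\otimes F_n=F_n\otimes\alpha_p$ up to homotopy.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Hom^{h,j}(1_n,F_n)=\Kh^{h,j+2n-n^2}(T(n,n)^!)$, and $\lambda_p^{(n)}$ corresponds to $(-h_p^{(n)},-q_p^{(n)})$. By Theorem \ref{thm:ren} and \eqref{eq:dual}, the group is $\Z$ in bidegree $\lambda_p^{(n)}$ and zero in bidegree $\lambda_p^{(n)}+(0,2)$. Property 1 holds because $1_n$ is the only smoothing of $F_n$ in homological degree $0$.

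For Property 2, put $\lambda=\lambda_{p-1}^{(n-2)}$. By \eqref{eq:pull},
\[
\Hom^{\lambda_p^{(n)}}(\cup_i,F_n\cup_i)\cong\Hom^{\lambda}(1_{n-2},F_{n-2})\oplus\Hom^{\lambda+(0,2)}(1_{n-2},F_{n-2}),
\]
where the second summand carries a dot on the cup. That summand is zero, so the group is generated by $\cup_i\otimes\alpha_{p-1}^{(n-2)}$. After closing up, the map $\alpha\mapsto\alpha\otimes\cup_i$ is induced by the saddle from the closure of $F_n$ to the closure of $F_ne_i$. This is dual to the saddle of Theorem \ref{thm:ren}. The $\Ext$ terms in \eqref{eq:dual} vanish for both links, so the map is an isomorphism.

For Property 3, stacking $F_n$ on either side is an autoequivalence. Hence both maps generate $\Hom^{\lambda_p^{(n)}}(F_n,F_n^2)\cong\Z$, and they agree up to a sign $\varepsilon$. Precomposing with $\alpha_p$ gives $\alpha_p\otimes\alpha_p=\varepsilon\,\alpha_p\otimes\alpha_p$, so it suffices to show that $\alpha_p\otimes\alpha_p$ has infinite order. Stack it on $p$ cups. By Property 2 the result is, up to sign, $p$ cups stacked on $\alpha_0^{(n-2p)}\otimes\alpha_0^{(n-2p)}$, which is the inclusion of the top-degree smoothing. No nonzero multiple of this is null-homotopic, since a homotopy would be a cobordism of degree $+1$ between diagrams without circles.
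\end{proof}

Let $C_p=C_p^{(n)}$ be the mapping cone of $\alpha_p^{(n)}$. By Property 2, up to a shift,
\begin{equation}\label{eq:conecup}
C_p^{(n)}\cup_i\simeq\cup_i\,C_{p-1}^{(n-2)}\qquad(p\ge1).
\end{equation}
The next statement is the integral version, in Bar-Natan's category, of the relation that Elias and Hogancamp call prediagonalizability.

\begin{proposition}\label{prop:diag}
With $d=\lfloor n/2\rfloor$, the complex $C_d\cdots C_1C_0$ is contractible.
\end{proposition}

\begin{proof}
For $n\le1$ the map $\alpha_0$ is the identity. Let $n\ge2$. The cone $C_0$ is equivalent to the quotient of $F_n$ by the smoothing $1_n$. Every other smoothing has the form $\cup_iY$, so $C_0$ is an iterated cone of shifts of such diagrams. By \eqref{eq:conecup} and induction on $n$,
\[
C_d^{(n)}\cdots C_1^{(n)}\cup_iY\simeq\cup_i\,C_{d-1}^{(n-2)}\cdots C_0^{(n-2)}Y\simeq0 .
\]
An iterated cone of contractible complexes is contractible.
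\end{proof}

\subsection{The case of 2-torus braids}

Write $G=F_2$, $e=e_1=\cup\cap$, $x=\alpha_1^{(2)}$ and $y=\alpha_0^{(2)}$. By Proposition \ref{prop:eigen}, $x\otimes\cup$ is an equivalence. On the other hand $y\otimes\cup=0$, because $G\cup$ is equivalent to a diagram in homological degree $-2$.

Let $\delta^+$ and $\delta^-$ be the dots on the upper and lower arcs of $e$, and let $E_s=e\sh{-s,1-2s}$. It is well known \cite[Section 6.2]{Kho00} that for $k\ge0$
\[
G^k\simeq\mathcal G_k=\big(E_{2k}\to\dots\to E_2\to E_1\to1_2\big),
\]
where the last map is the saddle and $E_{s+1}\to E_s$ is $\delta^++(-1)^s\delta^-$. Let $\tilde y\colon\mathcal G_k\to\mathcal G_{k+1}$ be the inclusion. Let $\tilde x\colon\mathcal G_k\sh{-2,-4}\to\mathcal G_{k+1}$ consist of the identities $E_s\to E_{s+2}$ and the saddle $1_2\to E_2$. Neck cutting shows that $\tilde x$ is a chain map, and clearly $\tilde x\tilde y=\tilde y\tilde x$.

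\begin{lemma}\label{lem:model}
Every monomial $\tilde x^a\tilde y^b$ has infinite order up to homotopy. The equivalences $G^k\simeq\mathcal G_k$ and the sign of $x$ can be chosen so that $x\otimes G^k=\tilde x$ and $y\otimes G^k=\tilde y$ for all $k\ge0$.
\end{lemma}

\begin{proof}
The matrix element of $\tilde x^a\tilde y^b$ that starts at $1_2$ is an identity or a saddle. A homotopy cannot change it, since that would require a cobordism $1_2\to e$ of degree $+1$. So these maps are indivisible and have infinite order. The groups containing $\tilde x$ and $\tilde y$ are infinite cyclic, generated by $x\otimes G^k$ and $y\otimes G^k$. Change the signs of the equivalences one after another so that $y\otimes G^k=\tilde y$. Then $x\otimes G^k=\varepsilon_k\tilde x$ with $\varepsilon_k=\pm1$. Since $x$ and $y$ commute by Proposition \ref{prop:eigen}, and $\tilde x\tilde y$ has infinite order, $\varepsilon_k$ does not depend on $k$.
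\end{proof}

\section{Composing tangles and Khovanov homology}

Fix a twist family. Regard its diagram as a planar arc diagram whose inputs are the boxes and the remaining crossings. Let $M_k$ be the homology obtained by putting the normalized complex $F_{n_i}^{k_i}$ into the $i$th box, and let $M=\bigoplus_{k\in\N^r}M_k$. Each full twist adds fixed numbers of positive and negative crossings, so $M_k$ is $\Kh^{*,*}(L(k))$ up to a shift $s_0+\sum k_is_i$. From now on we use the gradings of $M$. We write $\be_i$ for the standard basis of $\Z^r$.

Let $\alpha_{i,p}$ act by $\alpha_p\otimes F_{n_i}^{k_i}$ in the $i$th box. By Proposition \ref{prop:eigen}, it does not matter whether the new twist is inserted above, below or between the old ones. Maps of even homological degree which act in different places commute. Therefore $M$ is a graded $S$-module, and $\alpha_{i,p}$ has bidegree $\lambda_p^{(n_i)}$.

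\subsection{Finite generation}

\begin{proof}[Proof of Theorem \ref{thm:fg}]
We prove that $M$ is finitely generated by induction on $r$, allowing arbitrary bounded complexes in the fixed inputs. The case $r=0$ is clear. Let $r\ge1$, $F=F_{n_1}$ and $d=\lfloor n_1/2\rfloor$. For a complex $X$ on $n_1$ strands, let $M(X)$ be the $S$-module defined with $F^{k_1}X$ in the first box. Then $M(FX)$ is the part of $M(X)$ with $k_1\ge1$. The map $\alpha_p\otimes X$ has cone $C_pX$ and induces multiplication by $\alpha_{1,p}$. This gives an exact sequence of $S$-modules
\[
M(X)\xrightarrow{\ \alpha_{1,p}\ }M(FX)\longrightarrow M(C_pX).
\]

Suppose that $M(C_pX)$ is finitely generated. The part of $M(X)/\alpha_{1,p}M(X)$ with $k_1\ge1$ embeds in $M(C_pX)$, so it is finitely generated because $S$ is Noetherian. The part with $k_1=0$ is finitely generated by induction, with $X$ as a fixed input. Lift homogeneous generators of $M(X)/\alpha_{1,p}M(X)$ to $M(X)$. Induction on $k_1$ shows that the lifts generate $M(X)$.

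By Proposition \ref{prop:diag}, $M(C_d\cdots C_0)=0$. Applying the previous paragraph to $X=C_{p-1}\cdots C_0$ for $p=d,\dots,0$ shows that $M=M(1_{n_1})$ is finitely generated.

The $\Z$-torsion of $M$ is an $S$-submodule, so it is finitely generated and is annihilated by one positive integer. The multiplicity of $\Z$ in each degree is the dimension of $M\otimes\Q$ in that degree. For a prime $\ell$, the multiplicity of $\Z/\ell^a\Z$ is the dimension of
\[
\big(\ell^{a-1}M\cap\ker\ell\big)\big/\big(\ell^aM\cap\ker\ell\big).
\]
Both are finitely generated graded modules over a polynomial ring over a field. Their Hilbert series therefore have the stated form.
\end{proof}

\subsection{Reversing the sign on two strands}

We call a box with two strands a \emph{band}. The next lemma lets the module $M$ see negative values of the parameter of one band.

\begin{lemma}\label{lem:square}
Suppose the first box is a band, and write $x_1=\alpha_{1,1}$ and $y_1=\alpha_{1,0}$. For $N\ge1$ and $k\in\N^r$ with $k_1\ge N$ there is an exact sequence of homogeneous maps
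\[
M_{k-N\be_1}^{\oplus2}\xrightarrow{(x_1^N,\,y_1^N)}M_k\longrightarrow\Kh^{*,*}\big(L(k-2N\be_1)\big)\longrightarrow M_{k-N\be_1}^{\oplus2}\xrightarrow{(x_1^N,\,y_1^N)}M_k .
\]
\end{lemma}

\begin{proof}
The cone of $y^N\colon1_2\to G^N$ is equivalent to an iterated cone of diagrams of the form $\cup Y$, and $x^N\otimes\cup$ is an equivalence. So $\operatorname{Cone}(x^N)\operatorname{Cone}(y^N)$ is contractible. Up to shifts, this complex is the total complex of
\[
1_2\longrightarrow G^N\oplus G^N\longrightarrow G^{2N},
\]
where the components of the second map are $\pm x^N\otimes G^N$ and $\pm G^N\otimes y^N$. Stack it on $G^{k_1-2N}$, insert it in the first box, and take the long exact sequence in homology. As $k_1\ge N$, the second map becomes multiplication in $M$.
\end{proof}

\subsection{Comparing homological and internal gradings}

\begin{proof}[Proof of Theorem \ref{thm:types}]
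The implication $1\Rightarrow2$ is trivial.

$3\Rightarrow1$. We have $\lambda_0^{(n)}=0$, and for $n=2,3,4,5$ the vectors $-\lambda_p^{(n)}$ with $p\ge1$ are
\[
(2,4);\qquad(4,6);\qquad(6,8),\ (8,12);\qquad(8,10),\ (12,16).
\]
So for each of the five types, the degrees of the variables of $S$ are linearly independent in $\Z^r\times\Z^2$. Split $M$ according to the cosets of the lattice that they span. There are finitely many nonzero summands. Each of them is graded by vectors $w=(w_\alpha)$, with one integer coordinate for every variable $\alpha$, and $\alpha$ raises only $w_\alpha$.

Choose a finite graded presentation of each summand, and an integer $B$ larger than the absolute values of all coordinates of its generators and relations. Then $M_w=0$ if some $w_\alpha\le-B$, and
\begin{equation}\label{eq:stable}
\text{multiplication by $\alpha$ is bijective on $M_w$ whenever $w_\alpha\ge B$.}
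\end{equation}
Indeed, both statements hold for the two free modules of the presentation. Hence $M_w\cong M_{\bar w}$, where $\bar w$ is the point nearest to $w$ with all coordinates in $[-B,B]$, and these isomorphisms are compatible with the multiplication maps. This proves the claim for $k\in\N^r$.

For type $(2,3)$ with $k_1<0\le k_2$, apply Lemma \ref{lem:square}. By the previous paragraph, the homogeneous components of the maps $(x_1^N,y_1^N)$ fall into finitely many isomorphism classes as $N$ and the degree vary. So each group $\Kh^{h,j}(L(k))$ is an extension of two groups from a finite list. Its rank and the order of its torsion subgroup are therefore bounded. The remaining signs follow from \eqref{eq:dual}, because the mirror image of $L(k)$ is $L'(-k)$ for a twist family $L'$ of the same type.

$2\Rightarrow3$. We first show that for $2\le n\le7$ the polynomial ring
\[
R_n=\Z[w_i\mid\lceil n/2\rceil<i\le n]
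\]
injects into the homology of the complex $\mathcal V_n$ of Theorem \ref{thm:hog}. The differential is linear in the $w_i$. So it suffices to show that no monomial of $R_n$ appears in $d\theta_I$, where $\theta_I=\prod_{i\in I}\theta_i$. Suppose that $w_{i_1}\cdots w_{i_b}$ does. Adding the two gradings gives $2b=3|I|+1$, so $|I|=2s+1$ and $b=3s+2$ for some $s\ge0$. The second grading then gives
\[
(3s+2)\Big(\frac n2+1\Big)\le i_1+\dots+i_b=\sum_{i\in I}(i+1)\le(2s+1)(n+1-s).
\]
This says $sn\ge4s^2+4s+2$, which is false for $n\le7$.

Now take a type which is not on the list. Put $n_i'=n_i$ if $n_i\le7$, and otherwise let $n_i'\in\{6,7\}$ have the parity of $n_i$. Close off $n_i-n_i'$ strands of the $i$th box with cups and caps, and close the others as a braid. By \eqref{eq:pull} we obtain a twist family in which $L(k)$ is the split union of the closures of the $F_{n_i'}^{k_i}$ and a fixed unlink.

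The ring $R=\bigotimes_iR_{n_i'}$ has $\sum_i\lfloor n_i'/2\rfloor$ variables. Either there are at least three, or the type is $(2,2)$ or $(3,3)$ and there are two of the same bidegree. In both cases two different monomials $\mu,\mu'$ of $R$ have the same bidegree. So do the $N+1$ monomials $\mu^a\mu'^{N-a}$. By Theorem \ref{thm:hog} and the Künneth formula, some group $\Kh^{h,j}(L(k))$ has rank greater than $N$ when all $k_i$ are large. As $N$ is arbitrary, Statement 2 fails.
\end{proof}

\begin{example}\label{ex:torus}
For type $(4)$ or $(5)$, the three coordinates of $w$ add up to $k$ plus a constant. So \eqref{eq:stable} applies to at least one variable once $k$ is large. Apply this to each residue of $m$ modulo 4. For all large $m$ and all $(h,j)$, the group $\Kh^{h,j}(T(4,-m-4))$ is isomorphic to one of
\[
\Kh^{h,j+12}(T(4,-m)),\qquad\Kh^{h+6,j+20}(T(4,-m)),\qquad\Kh^{h+8,j+24}(T(4,-m)).
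\]
Each of the three recursions holds in a half-space of triples $(h,j,m)$. The first and the last are those of \cite{Kel25}, and the middle one covers the remaining degrees. For $T(5,-m-5)$ the three shifts are $(0,20)$, $(8,30)$ and $(12,36)$.
\end{example}

\section{Twists of opposite signs}

By Lemma \ref{lem:square}, the quotients $M/(x_1^N,y_1^N)M$ embed in the homology of links with twists of both signs. We will find torsion in these quotients from linear relations between ratios of eigenmaps.

\subsection{Cutting the bands}

Call a twist family \emph{banded} if each box is either a band, or has four strands and sits directly on top of two bands. In the second case the diagram contains $F_4^a(G^k\sqcup G^l)$. For the $i$th box put
\[
x_i=\alpha_{i,n_i/2},\qquad y_i=\alpha_{i,n_i/2-1},\qquad\text{and}\qquad z_i=\alpha_{i,0}\ \text{ if }n_i=4 .
\]
Let $W$ be the part of the localization $M[x_1^{-1},\dots,x_r^{-1}]$ in degree $k=0$. The localization is then $W\otimes\Z[x_1^{\pm1},\dots,x_r^{\pm1}]$. The ratios $u_i=y_i/x_i$ act on $W$ with bidegree $(2,4)$.

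Let $L_\infty$ be the diagram obtained by putting $e$ into every band and $1_4$ into every other box. Each band $b$ leaves an upper and a lower arc in $L_\infty$. For a component $K$ of $L_\infty$ define
\[
\kappa_K=\sum_{\text{upper arc of $b$ on }K}u_b\ -\sum_{\text{lower arc of $b$ on }K}u_b .
\]
A \emph{flow} is a choice of an integer $v_b$ for every band such that all $\kappa_K$ vanish at $u_b=v_b$.

\begin{lemma}\label{lem:flow}
Suppose the family is banded and $L_\infty$ is a diagram of an unlink.
\begin{enumerate}
\item Every $\kappa_K$ acts as zero on $W$.
\item For every flow $v$ there is a nonzero homomorphism $\varphi\colon W\to\Q$ such that $\varphi\circ u_b=v_b\varphi$ for all bands $b$, and $\varphi\circ(z_i/x_i)=0$ for all 4-strand boxes $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compute $W$. By Lemma \ref{lem:model}, inverting $x_b$ replaces the band $b$ by the direct limit of the complexes $\mathcal G_k$ along $\tilde x$. This is the half-infinite complex
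\[
\Pi=\big(e\,\xi^0\to e\,\xi^1\to e\,\xi^2\to\cdots\big),
\]
in which $e\,\xi^a$ is the limit of the terms $E_{2k-a}$. It is the two-strand case of Rozansky's complex for $S^2\times S^1$ \cite{Roz10}. The formal variable $\xi$ has bidegree $(1,2)$, the differential on $e\,\xi^a$ is $\delta^++(-1)^{a+1}\delta^-$, and $u_b$ acts as $\xi^2$.

By \eqref{eq:conecup}, $C_2^{(4)}(e\sqcup e)$ is contractible. As $\Pi$ is bounded below, each homology group depends only on a finite truncation of $\Pi$. Hence $x_i$ acts bijectively for every 4-strand box $i$ once the variables $x_b$ of the bands are inverted. So $W$ is the homology of the diagram with $\Pi$ in every band and $1_4$ in every other box.

Up to a shift, the complex of this diagram is
\[
\Big(\mathcal C\otimes\Xi,\ \ d_{\mathcal C}+\sum_b\big(\delta_b^+\xi_b^++\delta_b^-\xi_b^-\big)\Big).
\]
Here $\mathcal C$ is the Khovanov complex of $L_\infty$, and $\Xi$ is the free abelian group on the monomials in the $\xi_b$. The operator $\xi_b^+$ raises the exponent $a$ of $\xi_b$ by one, with the Koszul sign, and $\xi_b^-$ does the same with the extra sign $(-1)^{a+1}$. Distinct operators $\xi_b^\pm$ anticommute, and $(\xi_b^\pm)^2=\pm u_b$.

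The dots make $\mathcal C$ a complex of modules over $\Z[\delta_b^\pm]$. A dot passes through a crossing up to sign and homotopy, the homotopy being the reversed saddle. In particular, dots can be moved away from any Reidemeister move. So the homology of $\mathcal C$ lies in a single homological degree and is $A=\Z[\delta_K]/(\delta_K^2)$, with one variable for each component, and a dot on $K$ acts as $\pm\delta_K$. A complex of modules with homology in a single degree is quasi-isomorphic to that homology, by truncation. Filtering by the degree in the $\xi_b$, we conclude that $W$ is the homology of
\begin{equation}\label{eq:koszul}
\Big(A\otimes\Xi,\ \ D=\sum_K\delta_K\eta_K\Big),
\end{equation}
compatibly with the $u_b$. Here $\eta_K$ is a signed sum of the operators $\xi_b^\pm$ that belong to the arcs on $K$. Distinct $\eta_K$ anticommute, and $\eta_K^2=\kappa_K$.

Let $\partial_K\colon A\to A$ delete $\delta_K$ from the monomials that contain it and kill the other monomials. Then $\partial_K\delta_K+\delta_K\partial_K=1$, and $\partial_K$ commutes with the other variables. Hence $D(\partial_K\eta_K)+(\partial_K\eta_K)D=\eta_K^2=\kappa_K$, which proves the first claim.

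The differential $D$ raises the number of dots by one. The part with all dots shows that $\Xi/\sum_K\eta_K\Xi$ is a direct summand of $W$ as a module over the $u_b$. Tensor it with $\Q$ and set $u_b=v_b$. The space $\Xi\otimes\Q/(u_b-v_b)$ is nonzero, and on it the $\eta_K$ anticommute and have square zero. They generate a nilpotent ideal, so their images do not span the space. Therefore $\overline W=W\otimes\Q/(u_b-v_b)$ is nonzero.

Finally, $j-2h$ is bounded on the complex \eqref{eq:koszul}, while $z_i/x_i$ has bidegree $(8,12)$ and lowers $j-2h$ by 4. So the commuting operators $z_i/x_i$ are nilpotent, and their images do not span $\overline W$. Take for $\varphi$ a nonzero functional on $\overline W$ that vanishes on these images.
\end{proof}

\begin{lemma}\label{lem:sum}
The sign of $\alpha_1^{(4)}$ can be chosen so that the following holds in every banded family. If the 4-strand box $i$ sits on the bands $b$ and $b'$, then $u_i=u_b+u_{b'}$ on $W$.
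\end{lemma}

\begin{proof}
Write $\hat x=\alpha_2^{(4)}$ and $\hat y=\alpha_1^{(4)}$. Consider first the braid closures of $F_4^a(G^k\sqcup G^l)$, so that $M$ consists of morphisms out of $1_4$. The complex \eqref{eq:koszul} has two variables $\delta,\delta'$ and two variables $\xi,\xi'$, and the identity of $1_4$ gives the class of $1$. The chains whose bidegree exceeds that of $1$ by $(2,4)$ are spanned by $\xi^2$, $\xi\xi'$ and $\xi'^2$. The first and the last are cycles, while $D(\xi\xi')=2\delta\xi^2\xi'-2\delta'\xi\xi'^2\ne0$. So $u_i\cdot1=(\gamma u_b+\gamma'u_{b'})\cdot1$ for some integers $\gamma,\gamma'$.

Recall that $x_i$ acts bijectively once $x_b$ and $x_{b'}$ are inverted. Clearing denominators, we get for some $k\ge1$ an identity of morphisms $1_4\to F_4(G^k\sqcup G^k)$:
\begin{equation}\label{eq:rel}
\hat y\otimes(x^k\sqcup x^k)=\hat x\otimes\big(\gamma\,(x^{k-1}y\sqcup x^k)+\gamma'\,(x^k\sqcup x^{k-1}y)\big).
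\end{equation}
This identity can be inserted between a 4-strand box and its two bands in any diagram. Hence $u_i=\gamma u_b+\gamma'u_{b'}$ in every banded family.

To find $\gamma$, stack \eqref{eq:rel} on $\cup_3$. The term with $\gamma'$ vanishes because $y\otimes\cup=0$, and $x^k\otimes\cup$ is an equivalence. By Proposition \ref{prop:eigen}, what remains is $\cup_3\otimes x^ky=\pm\gamma\,\cup_3\otimes\,x^ky$. Since $x^ky$ has infinite order, $\gamma=\pm1$.

To find $\gamma'$, close $F_4^a(G^k\sqcup G^l)$ with two nested caps $\nu$ above and two nested cups below. By \eqref{eq:pull}, $\nu F_4$ is equivalent to a diagram in homological degree $-8$, whereas $\hat y$ has homological degree $-6$. So $\nu\otimes\hat y=0$, and $u_i=0$ in this family. Here $L_\infty$ consists of two circles, one containing both upper arcs and the other both lower arcs. Thus $(v_b,v_{b'})=(1,-1)$ is a flow, and Lemma \ref{lem:flow} gives $\gamma-\gamma'=0$.
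\end{proof}

\subsection{A criterion for torsion}

Extend a flow to the 4-strand boxes by $v_i=v_b+v_{b'}$.

\begin{proposition}\label{prop:criterion}
Let $L$ be a banded family whose first box is a band and for which $L_\infty$ is an unlink. Let $m\ge2$ be an integer, $v$ a flow and $I\subset\{2,\dots,r\}$. Assume that
\begin{enumerate}
\item $v_1=1$, and $m$ divides $v_i$ for every $i\in I$;
\item $mu_1=\sum_{i\in I}\gamma_iu_i$ on $W$ for some integers $\gamma_i$.
\end{enumerate}
Then there are $k^\circ\in\N^r$ and $C\in\N$ such that for all $a>C$ and $N\ge2a$ the Khovanov homology of
\[
L\Big(k^\circ-N\be_1+a\sum_{i\in I}\be_i\Big)
\]
contains $\bigoplus_{c=1}^{a-C}\Z/m^c\Z$ as a subgroup.
\end{proposition}

\begin{proof}
Map $M$ to its localization, set every $x_i$ equal to $1$, and apply the functional of Lemma \ref{lem:flow}. By Lemma \ref{lem:sum} we obtain a nonzero map $\varphi\colon M\to\Q$ which is $S$-linear when $x_i,y_i,z_i$ act on $\Q$ by the integers $1,v_i,0$. By Theorem \ref{thm:fg}, $M$ has a finite set of homogeneous generators. Rescale $\varphi$ so that $\varphi(M)\subset\Z$, and choose a generator $g$ with $\varphi(g)\ne0$.

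Put $\Theta=\prod_{i\in I}x_i$ and $\Theta'=\sum_{i\in I}\gamma_iy_i\Theta/x_i$, both of which lie in $S$. By Assumption 2, the element $my_1\Theta-x_1\Theta'$ annihilates the localization. After multiplying $g$ by a monomial in the $x_i$, which does not change $\varphi(g)$, we have
\begin{equation}\label{eq:g}
my_1\Theta\,g=x_1\Theta'g .
\end{equation}
Let $k^\circ$ be the degree of $g$ in $\N^r$. For $0\le c\le a$ define
\[
f_c=\mu_c\,g,\qquad\mu_c=x_1^{N-c}y_1^c\,\Theta^a .
\]
These elements lie in $M_k$ with $k=k^\circ+N\be_1+a\sum_{i\in I}\be_i$, and their homological degrees are distinct. By Lemma \ref{lem:square} it suffices to estimate their orders in $M/(x_1^N,y_1^N)M$. The orders are finite, since \eqref{eq:g} gives $m^cf_c=x_1^N\Theta'^c\Theta^{a-c}g$.

Suppose that $\omega f_c\in(x_1^N,y_1^N)M$ for an integer $\omega$. Then $\omega f_c$ is an integer combination of terms $\mu g'$ of the same degree as $f_c$, where $g'$ is a generator and $\mu$ is a monomial divisible by $x_1^N$ or $y_1^N$. If $\mu$ contains some $z_i$, then $\varphi(\mu g')=0$, so assume that it does not. The degrees of $\mu$ and $\mu_c$ differ by $\deg g-\deg g'$, which lies in a fixed finite set. Also, replacing $x_i$ by $y_i$ raises the homological degree by 2. Hence there is a constant $C_0$, independent of $a$, $c$ and $N$, such that
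\begin{itemize}
\item the degrees of $\mu$ and $\mu_c$ in $\Z^r$ differ by a vector of $\ell^1$-norm at most $C_0$;
\item the total exponent of all the $y_i$ in $\mu$ differs from $c$ by at most $C_0$.
\end{itemize}
Let $a>C_0$. Then $c+C_0<N$, so $y_1^N$ does not divide $\mu$, and therefore $x_1^N$ does. By the first item, the $y_i$ with $i\notin I$ then have total exponent at most $C_0$ in $\mu$. By the second, those with $i\in I$ have total exponent at least $c-2C_0$. So for $c\ge2C_0$, Assumption 1 shows that $m^{c-2C_0}$ divides $\varphi(\mu g')$.

It follows that $m^{c-2C_0}$ divides $\varphi(\omega f_c)=\omega\,\varphi(g)$. Let $C=2C_0+C_1$, where $C_1$ bounds the exponents in the prime factorization of $\varphi(g)$. For $C<c\le a$ the order of $f_c$ is finite and divisible by $m^{c-C}$, so a multiple of $f_c$ has order exactly $m^{c-C}$.
\end{proof}

\subsection{Closures of 4-braids and 6-braids}

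\begin{proof}[Proof of Theorem \ref{thm:torsion}, Part 1]
Let $\beta=\sigma_2\sigma_1\sigma_3\sigma_2$, and consider the closures of $F_4^{k_3}\sigma_1^{2k_1}\sigma_3^{2k_2}\beta$. This family is banded. The diagram $L_\infty$ is the plat closure of $\beta$, which is a two-component unlink. Each component contains the upper arc of one band and the lower arc of the other. So $u_1=u_2$ by Lemma \ref{lem:flow}, and $u_3=2u_1$ by Lemma \ref{lem:sum}. Proposition \ref{prop:criterion} applies with $m=2$, $I=\{3\}$ and $v_1=v_2=1$.

We have $\beta\sigma_1=\sigma_3\beta$ and $F_4=\beta^2\sigma_1^2\sigma_3^2$. Hence the link depends only on $k_1+k_2$ and $k_3$, and it is the closure of $\beta^{2s+1}$ when $k_3=s$ and $k_1+k_2=-2s$. Take $a=s-k_3^\circ$ and $N=2s+k_1^\circ+k_2^\circ\ge2a$. For $s>k_3^\circ+C$ we obtain an element of order $2^{s-k_3^\circ-C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}, Part 2]
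A finite abelian group of order $m\ge2$ embeds in a direct sum of copies of $\Z/m\Z$. So it suffices to apply Proposition \ref{prop:criterion}, for each $m$, to a family of knots which are closed 6-braids.

Let $\beta'=\sigma_4\sigma_3\sigma_5\sigma_4$, which exchanges the second and third pairs of strands. Consider the closures of
\[
\prod_{s=0}^{m-1}\big(\Lambda_s\,\sigma_4\,\Phi_s\Lambda_s'\,\beta'\sigma_2\big)\cdot\Lambda_m\,\sigma_2\sigma_4 ,
\]
with $s$ increasing from top to bottom. Each $\Lambda_s$ and $\Lambda'_s$ is a row of three bands on the strands $(1,2)$, $(3,4)$, $(5,6)$, and each $\Phi_s$ is a box on the strands $1,\dots,4$. This family is banded. The diagram $L_\infty$ is a split union of plat closures of $\sigma_4$, $\beta'\sigma_2$ and $\sigma_2\sigma_4$. These are unlinks with two, two and one components respectively.

Write $\sa_s,\sbb_s,\scc_s$ for the operators $u$ of the bands of $\Lambda_s$, from left to right, and $\sa_s',\sbb_s',\scc_s'$ for those of $\Lambda_s'$. The relations $\kappa_K=0$ are
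\[
\sa_s=\sa_s',\qquad\sbb_s+\scc_s=\sbb_s'+\scc_s',\qquad\sa_s'+\scc_s'=\sa_{s+1}+\sbb_{s+1},\qquad\sbb_s'=\scc_{s+1}
\]
for $0\le s<m$, together with $\sa_m+\sbb_m+\scc_m=\sa_0+\sbb_0+\scc_0$. In particular, every row has the same sum $T$. By Lemma \ref{lem:sum} the operator of $\Phi_s$ is $\ell_s=\sa_s'+\sbb_s'=T-\scc_s'$. Hence $\sa_{s+1}=\sa_s+T-\ell_s-\sbb_{s+1}$. Summing over $s$ and substituting $T=\sa_0+\sbb_0+\scc_0$ gives
\[
m\,\scc_0=\sa_m-(m+1)\sa_0-m\,\sbb_0+\sum_{s=1}^m\sbb_s+\sum_{s=0}^{m-1}\ell_s .
\]
Take the band of $\scc_0$ as the first box, and let $I$ consist of the boxes that appear on the right-hand side. Then Assumption 2 holds. The values
\[
(\sa_s,\sbb_s,\scc_s)=(s,\,0,\,1-s),\qquad(\sa_s',\sbb_s',\scc_s')=(s,\,-s,\,1)
\]
form a flow. It gives $\scc_0=1$, $\sa_m=m$, and $0$ on every other box in $I$. So Assumption 1 holds as well.

It remains to arrange that the links are knots. The number of components does not depend on $k$. If the two strands of some band lie on different components, insert one crossing between them directly below the band. This merges the two components. It only adds a kink to $L_\infty$, so the argument above is unaffected. Repeat this until the two strands of every band lie on one component. The bands of $\Lambda_0$, $\Lambda_0'$ and $\Lambda_1$ together connect all six strands, so only one component is left.
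\end{proof}

\end{document}
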